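\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\zi}{z_{\rm in}}
\newcommand{\zo}{z_{\rm out}}
\newcommand{\pin}{p_{\rm in}}
\newcommand{\po}{p_{\rm out}}
\newcommand{\E}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Brownian spheres under pressure in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Brownian hard spheres flowing through a $d$-dimensional cube
between two reservoirs, at a volume fraction that stays positive as the
spheres shrink. We prove Fick's law for all $d\ge2$ and all reservoir
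densities: the steady current converges to the difference of the two
equilibrium pressures. If the reservoir densities are below a constant
depending only on $d$, we also show that the empirical density converges to
a profile which depends only on the distance from the inlet, and along which
the pressure is linear. For reservoir injection and in this range, this proves
a conjecture of Burdzy, Pal and Swanson and identifies the profile.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the steady flow of hard Brownian spheres through a box.
Burdzy, Pal and Swanson \cite{BPS} pushed Brownian rods into the unit interval
at one end, removed them at the other, and showed that the density settles at
$(1-x)/(1-x+\sigma^2/(2a))$, which is not harmonic. They conjectured that the
density of spheres pushed through a $d$-dimensional cube is also a function of
the distance from the inlet, and left its form open
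\cite[Remark 4.5]{BPS}. We will show that the quantity which is harmonic is the
\emph{equilibrium pressure} of the hard sphere gas.

Hard rods can be turned into point particles by deleting their lengths. This
device underlies \cite{BPS}, the hydrodynamic limit of Rost \cite{Ro}, and the
large deviation principle of Gavish, Nyquist and Peletier \cite{GNP}. It has no
analogue for $d\ge2$. For soft potentials, Varadhan \cite{V} derived a nonlinear
diffusion equation driven by the pressure when $d=1$, and Uchiyama \cite{U} did
so in higher dimensions under a hypothesis on the concentration of particles.
For hard spheres the same equation is predicted by physicists; see \cite{Sa}, and
\cite{BC} for a formal low density expansion. Rigorous work on the
multidimensional dynamics has mostly concerned equilibrium, for example
Osada's theorem \cite{O} that a tagged sphere diffuses.

On the lattice, Fick's law and the steady profile were obtained by Eyink,
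Lebowitz and Spohn \cite{ELS} and by Kipnis, Landim and Olla \cite{KLO}, using the
entropy method of \cite{GPV}. From these works we take the bound on entropy
production and the observation that, in a gradient system, the current can be
computed at the boundary. Our reservoirs are a hard core version of those that
Bertini and Posta \cite{BP} constructed for independent Brownian particles. We
know of no earlier proof of Fick's law, or of the steady profile, for Brownian
hard spheres at positive density with $d\ge2$.

The entropy method has two requirements that are in doubt for spheres. The first
is that particles can be rearranged locally, and yet there are locally jammed
packings of arbitrarily small density \cite{B,K}. The second is uniform
integrability of the collision forces, which a few long chains of nearly
touching spheres can destroy. We do not rule out such chains beforehand. We use
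instead the fact that spheres push and never pull. Near a reservoir this gives
a Gronwall inequality in the distance from the wall, and with it local
equilibrium at every density. In the bulk it gives a one-sided result: at low
density, jamming can only raise the stress along the flow. Conservation of
momentum then bounds the density from above, the second law of thermodynamics
bounds it from below, and the two bounds agree.

Section~\ref{sec:current} treats the current, at all densities.
Section~\ref{sec:profile} treats the profile, at densities that are small but
independent of the size of the spheres. Section~\ref{sec:disc} compares the
results with \cite{BPS} and lists what we have not proved.

\section{The current}\label{sec:current}

Here is the model in words. Spheres of diameter $1$ have their centers in
$\Lambda=(0,L)^d$, $d\ge2$. We write $x=(x^1,x')$. The centers move as Brownian
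motions with generator $\Delta$, reflecting from the other spheres and from the
side walls. A sphere is removed when its center reaches the inlet $\{x^1=0\}$ or
the outlet $\{x^1=L\}$. Reservoirs of activities $\zi>\zo>0$ feed spheres through
these faces wherever there is room. Dividing lengths by $L$ gives spheres of
diameter $1/L$ in the unit cube.

For the formal definition, let $\Omega$ be the set of finite
$\eta\subset\bar\Lambda$ whose points are at mutual distances at least $1$. Let
$d\eta$ be the measure equal to $dx_1\cdots dx_k/k!$ on configurations with $k$
points, and write $\eta+x$ for $\eta\cup\{x\}$. With
$U(\eta)=\{x\in\Lambda:\dist(x,\eta)>1\}$, we have
\[
\int\sum_{x\in\eta}h(x,\eta\setminus\{x\})\,d\eta
=\iint_{U(\eta)}h(x,\eta)\,dx\,d\eta .
\]
Let $\mathcal C$ be the set of functions $u$ on $\Omega$ which are Lipschitz in
the positions and satisfy $u(\eta+x)=u(\eta)$ whenever $x^1\in\{0,L\}$. Let
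$\mathcal F$ be its closure in the norm $(\int u^2+|\nabla u|^2)^{1/2}$. Put
$\Psi(\eta)=\sum_{x\in\eta}\psi(x^1)$, where $\psi$ is affine,
$\psi(0)=\log\zi$ and $\psi(L)=\log\zo$. The density $f_t$ of the configuration
$\eta_t$ is defined by the forward equation
\begin{equation}\label{eq:forward}
e^{-\Psi}f_t\in\mathcal F,\qquad
\frac d{dt}\int uf_t\,d\eta=-\int\nabla u\cdot\nabla f_t\,d\eta
\quad\text{for all }u\in\mathcal F .
\end{equation}
This is the heat equation with Neumann conditions at collisions and side walls,
and with
\begin{equation}\label{eq:bc}
f(\eta+x)=\zi f(\eta)\ \text{ if }x^1=0,\qquad
f(\eta+x)=\zo f(\eta)\ \text{ if }x^1=L .
\end{equation}
We allow any square integrable initial probability density $f_0$; the empty box
is an example. By Lions' theorem \cite[Theorem 10.9]{Br}, \eqref{eq:forward} has a
unique solution. Testing with $1$ and with the negative part of $e^{-\Psi}f_t$
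shows that $f_t$ is a probability density. We study the time average
$f^T=T^{-1}\int_0^Tf_t\,dt$.

For a density $f$ and $s\in[0,1]$, define
\begin{align*}
n(s)&=L^{1-d}\iint f(\eta+x)\,dx'd\eta,\qquad
J(s)=-L^{2-d}\iint\partial_{x^1}f(\eta+x)\,dx'd\eta,\\
I(s)&=L^{3-d}\iint\frac{|\nabla_xf(\eta+x)|^2}{f(\eta+x)}\,dx'd\eta,
\end{align*}
where $x$ runs over $U(\eta)\cap\{x^1=sL\}$. Thus $n(s)$ is the mean density on a
cross-section, and $L^{d-2}J(s)$ is the mean net number of spheres crossing it
per unit time. The \emph{current} is $j=j(f)=\int_0^1J(s)\,ds$. By the
Cauchy--Schwarz inequality $J^2\le nI$, so
\begin{equation}\label{eq:CS}
I\ge 2wJ-w^2n\qquad\text{for every real }w .
\end{equation}

For a bounded set $D$ let $Z(D)=\int_{\eta\subset D}z^{|\eta|}d\eta$, the integral
being over hard core configurations. As all sides of a box $D$ tend to infinity,
$|D|^{-1}\log Z(D)$ converges to the \emph{pressure} $P(z)$; see
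\cite[Chapter 3]{Ru}. We assume throughout that $\zi$ is fixed, and that $\zo$ is
either fixed or tends to $0$, at any speed, as $L\to\infty$. The second case
describes an absorbing outlet. Put $\pin=P(\zi)$ and $\po=\lim P(\zo)$.

\begin{theorem}\label{th:current}
For every $d\ge2$, every $\zi>\zo$ as above, and any initial densities,
\[
\lim_{L\to\infty}\limsup_{T\to\infty}\big|j(f^T)-(\pin-\po)\big|=0 .
\]
\end{theorem}

In words, the current is minus the gradient of the pressure. There is no
restriction on the activities. The reservoirs may be arbitrarily near close
packing, and they may lie at a phase transition or on opposite sides of one.

We need four lemmas. In this section $C$ may depend on $d$ and $\zi$. The first
lemma replaces $f^T$ by a regular and almost stationary density.

\begin{lemma}\label{lem:steady}
Fix $L$ and $f_0$, and let $\delta=\zo^2/L$. For all large $T$ there is a positive
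Lipschitz probability density $f$ satisfying \eqref{eq:bc}, such that
$\int|f-f^T|\,d\eta+|j(f)-j(f^T)|\le\delta$ and
\begin{equation}\label{eq:steady}
\|J-j\|_{L^2(0,1)}\le\delta,\qquad
\int_0^1I\,ds\le j\log\frac{\zi}{\zo}+\delta .
\end{equation}
\end{lemma}

\begin{proof}
Test \eqref{eq:forward} with $\sum_x\phi(x^1/L)$, where $\phi(0)=\phi(1)=0$. This
gives $L^2\frac d{dt}\int\phi n=\int\phi'J$. Since $\int n\le C$, the function $J$
associated with $f^T$ is within $CL^2/T$ of its mean.

Next let $g_t=e^{-\Psi}f_t$, test with $\log(g_t+\gamma)$, integrate in time, and
let $\gamma\downarrow0$. The entropy $\int g\log g\;e^\Psi d\eta$ is finite at time
$0$ and bounded below. Hence
\[
\int_0^T\!\!\int\Big(\frac{|\nabla g_t|^2}{g_t}+\nabla g_t\cdot\nabla\Psi\Big)
e^\Psi\,d\eta\,dt
\]
is bounded above uniformly in $T$. The integrand equals
$|\nabla f_t|^2/f_t-\nabla f_t\cdot\nabla\Psi$, which is convex in $f_t$. Its
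integral over $\Omega$ is $L^{d-2}(\int I-j\log(\zi/\zo))$. So $f^T$ satisfies
\eqref{eq:steady} with errors $O(1/T)$.

Finally, approximate $e^{-\Psi}f^T+\gamma$ in $\mathcal F$ by elements of
$\mathcal C$ bounded below by $\gamma$. Along this approximation $J$ converges in
$L^2$ and $\int I$ converges. Adding $\gamma e^\Psi$ to $f^T$ raises $\int I$ by at
most $O(\gamma)$, because $\int I$ is subadditive in $f$. Take $\gamma$ small and
normalize.
\end{proof}

From now on $f=f_L$ is a density given by Lemma~\ref{lem:steady}, for an arbitrary
choice of large $T=T(L)$. It is enough to prove our theorems for such sequences.
We write $\Pb$ and $\E$ for probability and expectation under $f$.

Let $d\kappa=d\zeta\,dy\,d\omega$ be the measure on triples $(\zeta,x,y)$ such that
$x=y+\omega$, $|\omega|=1$ and $\zeta+x+y\in\Omega$. It is symmetric in $x$ and $y$.
Suppose that $h(x,\eta)$ is Lipschitz in $x$, and let $H(t)$ be its integral over
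$\eta$ and over $x\in U(\eta)\cap\{x^1=t\}$. The divergence theorem in
$U(\eta)\cap\{x^1<t\}$ gives
\begin{equation}\label{eq:div}
H(t)=H(0)+\iint_{x^1<t}\partial_{x^1}h\,dx\,d\eta
+\int_{x^1<t}(x^1-y^1)\,h(x,\zeta+y)\,d\kappa .
\end{equation}
Define the \emph{stress} across a cross-section by
\[
S(s)=n(s)+L^{1-d}\int_{x^1<sL<y^1}|x^1-y^1|\,f(\zeta+x+y)\,d\kappa .
\]

\begin{lemma}\label{lem:mom}
We have $n(0)\le\zi$, $n(1)\le\zo$, and
\begin{equation}\label{eq:mom}
j=n(0)-n(1),\qquad |S(s)-n(1)-j(1-s)|\le\delta .
\end{equation}
For $0<a<1$ we have $\int_0^aI\le\zi/(1-a)+C/L$. If $j>0$, then
\begin{equation}\label{eq:local}
\int_0^aI\,ds\le j\log\frac{\zi}{\zo+j(1-a)}+\frac CL .
\end{equation}
\end{lemma}

\begin{proof}
The first two bounds follow from \eqref{eq:bc}. Apply \eqref{eq:div} to
$h=f(\eta+x)$. Pairs with both centers to the left of $t$ cancel, so
$S(s)=n(0)-\int_0^sJ$. Since $S(1)=n(1)$, we get \eqref{eq:mom}.

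If $j\le0$, then $\int I\le\delta$. If $j>0$, use \eqref{eq:CS} on $[a,1]$ with
$w=j/(\zo+j(1-s))$, together with $n\le S\le\zo+j(1-s)+\delta$. The errors are at
most $C\delta/\zo^2=C/L$, so
\[
\int_a^1I\,ds\ge j\log\frac{\zo+j(1-a)}{\zo}-\frac CL .
\]
Subtracting this from \eqref{eq:steady} gives \eqref{eq:local}. The remaining bound
follows because $j\log(A/j)\le A$ for $A>0$.
\end{proof}

It remains to compute $n(0)$ and $n(1)$. The next lemma carries the relation
\eqref{eq:bc} from the wall to any fixed depth. It needs no information about
jamming.

\begin{lemma}\label{lem:peel}
Let $z=\zi$ and $e(x,\eta)=|f(\eta+x)-zf(\eta)|$. For every fixed $K$,
\[
L^{1-d}\iint_{U(\eta)\cap\{x^1<K\}}e(x,\eta)\,dx\,d\eta\le C_KL^{-1/2}.
\]
If $\zo$ is fixed, the same holds at the outlet with $z=\zo$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:div} to $h=e$. By \eqref{eq:bc}, $H(0)=0$. In the part of the last
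integral where $x^1<y^1$, exchange the names of $x$ and $y$. That integral becomes
\[
\int_{y^1<x^1<t}|x^1-y^1|\,e(x,\zeta+y)\,d\kappa
-\int_{y^1<x^1,\ y^1<t}|x^1-y^1|\,e(y,\zeta+x)\,d\kappa .
\]
The second domain contains the first. On the first,
\[
e(x,\zeta+y)-e(y,\zeta+x)\le z\,|f(\zeta+y)-f(\zeta+x)|
\le z\,e(y,\zeta)+z\,e(x,\zeta).
\]
Each term on the right involves only one of the two touching spheres, so the
position of the other can be integrated out. Therefore
\[
H(t)\le\iint_{x^1<t}|\partial_{x^1}f(\eta+x)|\,dx\,d\eta+C\int_0^tH(t')\,dt' .
\]
The slab $\{x^1<K\}$ holds at most $C_KL^{d-1}$ spheres. By the Cauchy--Schwarz
inequality and Lemma~\ref{lem:mom}, the first term is at most
$C_K(L^{d-2}L^{d-1})^{1/2}$ for $t\le K$. Gronwall's inequality completes the
proof. For fixed $\zo$, \eqref{eq:steady} bounds $\int_0^1I$, and the same argument
applies at the outlet.
\end{proof}

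The last lemma concerns equilibrium. It is a form of the classical virial and
contact theorems \cite{HM,Pr}. We need it for hard cores, at every activity and
uniformly in the boundary condition, so we give a proof.

Let $Q=(0,K)\times(0,K^2)^{d-1}$. Let $\zeta$ be a hard core configuration in
$\{x^1\ge0\}\setminus Q$, and $D=\{x\in Q:\dist(x,\zeta)>1\}$. Let $G_D$ be the
probability measure proportional to $z^{|\eta|}d\eta$ on configurations in $D$.
Give the pairs $\pi=\{x,x+\omega\}\subset D$, $|\omega|=1$, the measure
$m(d\pi)=\frac12z^2(\omega^1)^2d\omega\,dx$. Put
\[
Y(\eta)=|\eta|+m\{\pi:\dist(\pi,\eta)>1\}.
\]

\begin{lemma}\label{lem:wall}
For every $z>0$, as $K\to\infty$ and uniformly in $\zeta$,
\begin{align}
|Q|^{-1}\int Y\,dG_D&\to P(z),\label{eq:virial}\\
zK^{2-2d}\int_{\bar D\cap\{x^1=0\}}G_D(\dist(x,\eta)>1)\,dx'&\to P(z).
\label{eq:contact}
\end{align}
\end{lemma}

\begin{proof}
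For $|t|\le1/2$ let $D_t$ be the image of $D$ under $x^1\mapsto K-(1+t)(K-x^1)$, and
let $F(t)=\log Z(D_t)$. The set $D_t$ lies between two boxes whose sides differ by
$O(1)$. Hence $F(t)/|Q|\to(1+t)P(z)$, uniformly in $\zeta$. We will show that
$F(t)+C|Q|t^2$ is convex. It then follows that $F'(0)/|Q|\to P(z)$.

Pull configurations back from $D_t$ to $D$. The activity becomes $z(1+t)$, and the
hard core becomes an ellipsoid which shrinks as $t$ grows. Write $E_t,m_t,Y_t$ for
the expectation, the pair measure and the function $Y$ belonging to $D_t$. For a
Lipschitz function $h$ of the pulled back configuration, differentiating the
activity and the domain of integration gives
\[
(1+t)\,e^{-F}\frac d{dt}\big(e^FE_th\big)
=E_t\Big[|\eta|h(\eta)+\int_{\dist(\pi,\eta)>1}h(\eta+\pi)\,m_t(d\pi)\Big].
\]
Taking $h=1$ gives $(1+t)F'=E_tY_t$. Taking $h=Y_t$ gives
\begin{align*}
(1+t)\frac d{dt}E_tY_t={}&\operatorname{Var}_tY_t+(1+t)E_t\,\partial_tY_t\\
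&+E_t\int_{\dist(\pi,\eta)>1}\big(Y_t(\eta+\pi)-Y_t(\eta)\big)\,m_t(d\pi).
\end{align*}
Adding a pair changes $Y_t$ by at most $C$, and $m_t$ has mass at most $C|Q|$. Also
$|\partial_tY_t|\le C|Q|$, because the set where a sphere can be inserted has a
boundary of area at most $C|Q|$, which moves at bounded speed. The variance is
nonnegative and $0\le F'\le C|Q|$. Hence $F''\ge-C|Q|$, as claimed, and
\eqref{eq:virial} follows.

We can also compute $F'(0)$ by moving the boundary of $D$. It is the integral over
$\partial D$ of $z\,G_D(\dist(x,\eta)>1)$ times the outward normal velocity. That
velocity is $K$ on $\{x^1=0\}$. Within distance $1$ of $\{x^1=K\}$ it is at most $1$,
on an area $O(K^{2d-2})$. On the rest of $\partial D$ it is at most $K$, on an area
$O(K^{2d-3})$. Since $|Q|=K^{2d-1}$, we obtain \eqref{eq:contact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:current}]
Let $z=\zi$. By \eqref{eq:bc}, $n(0)$ is the average of $z\,\Pb(\dist(x,\eta)>1)$
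over the inlet. Fix $K$ and cover the inlet, up to a fraction $O(K^2/L)$, by the
bases of disjoint translates of $Q$. For one translate write $\eta=\xi+\zeta$, with
$\xi$ inside and $\zeta$ outside. Removing the points of $\xi$ one at a time gives
\[
\iint|f(\xi+\zeta)-z^{|\xi|}f(\zeta)|\,d\xi\,d\zeta
\le C_K\iint_{U(\eta)\cap Q}e(x,\eta)\,dx\,d\eta .
\]
By Lemma~\ref{lem:peel}, the average of the right side over the translates tends to
$0$. So, on average, the conditional law of $\xi$ given $\zeta$ approaches $G_D$ in
total variation. Let $L\to\infty$ and then $K\to\infty$. By \eqref{eq:contact},
$n(0)\to\pin$.

If $\zo$ is fixed, the same argument gives $n(1)\to\po$. Otherwise
$n(1)\le\zo\to0=\po$. Now apply \eqref{eq:mom}.
\end{proof}

By \eqref{eq:mom}, we have also shown that at every density
\begin{equation}\label{eq:linear}
S(s)\to p(s):=(1-s)\pin+s\po\qquad\text{uniformly on }[0,1].
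\end{equation}

\section{The density profile}\label{sec:profile}

We now describe where the spheres are. Let $B_r$ be the ball of radius $r$ about
$0$, and $v=|B_1|$. We use the following facts about small $z$
\cite[Sections 4.2 and 4.3]{Ru}. The correlation functions of the Gibbs measures in
growing boxes converge, away from the boundary, to translation invariant functions
$\rho^z_m\le z^m$ which solve the Kirkwood--Salsburg equations. The density is
$\rho(z)=\rho^z_1=zP'(z)=z+O(z^2)$. The pressure is an analytic function $\Pi$ of
the density,
\[
P(z)=\Pi(\rho(z)),\qquad \Pi(\rho)=\rho+\tfrac v2\rho^2+O(\rho^3).
\]
In particular $\Pi''\ge v/2$ near $0$. With these facts \eqref{eq:virial} becomes
\begin{equation}\label{eq:vir2}
\frac12\int_{|\omega|=1}(\omega^1)^2\rho_2^z(0,\omega)\,d\omega=P(z)-\rho(z).
\end{equation}

\begin{theorem}\label{th:profile}
For every $d\ge2$ there is $z_*>0$ such that the following holds if $\zi\le z_*$.
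Define $\bar\rho$ by
\[
\Pi(\bar\rho(s))=(1-s)\pin+s\po,\qquad 0\le s\le1 .
\]
Then for any initial densities and every continuous $\phi$ on $[0,1]^d$,
\[
\lim_{L\to\infty}\limsup_{T\to\infty}\frac1T\int_0^T
\E\,\Big|L^{-d}\sum_{x\in\eta_t}\phi(x/L)
-\int_{[0,1]^d}\phi(x)\bar\rho(x^1)\,dx\Big|\,dt=0 .
\]
\end{theorem}

So the empirical density is deterministic in the limit and is constant on
cross-sections. At each depth it is the density of the equilibrium gas whose
pressure interpolates linearly between the reservoirs.

The main step is to show that the stress lies above the tangents to $\Pi$. Fix
$0<a<b<1$ and $R>0$. Let $\langle\cdot\rangle$ denote the average over those points
$q\in\Lambda$ with $aL<q^1<bL$ which are at distance at least $100R$ from
$\partial\Lambda$. For $\lambda>0$ put
\begin{align*}
\Phi_L&=\frac1{b-a}\int_a^b
\big(S(s)-\Pi(\lambda)-\Pi'(\lambda)(n(s)-\lambda)\big)\,ds,\\
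V_L&=\Big\langle\E\Big(\frac{|\eta\cap(q+B_R)|}{|B_R|}-\lambda\Big)^2\Big\rangle .
\end{align*}
In the rest of this section $c$ and $C$ depend only on $d$, and $o(1)$ refers to
$L\to\infty$ with everything else fixed.

\begin{proposition}\label{prop}
There are $\rho_*>0$ and an integer $r_0$, depending only on $d$, such that for
$0<\lambda\le\rho_*$ and $R\in\{r_0,2r_0,4r_0,\dots\}$,
\begin{equation}\label{eq:prop}
V_L\le C\lambda^{-2}R^{d-1}\big(\Phi_L+CR^{-d}\big)+o(1).
\end{equation}
In particular, $\liminf_{L\to\infty}\Phi_L\ge0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:profile}]
Choose $z_*$ with $\rho(z_*)=\rho_*$. The functions $n\le S$ are uniformly bounded.
Let $n_\infty$ be a weak limit point. Take $\lambda=\bar\rho((a+b)/2)$. By
\eqref{eq:linear}, along the subsequence,
\begin{equation}\label{eq:limphi}
\Phi_L\to\Pi'(\lambda)\Big(\lambda-\frac1{b-a}\int_a^bn_\infty\,ds\Big).
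\end{equation}
The limit is nonnegative for every interval, so $n_\infty\le\bar\rho$ almost
everywhere.

For the opposite bound let $j_\infty=\pin-\po$ and $w=j_\infty/\bar\rho$, and define
$z(s)$ by $P(z(s))=p(s)$. Since $dP=\rho\,d\log z$, we have
$\int_0^aw\,ds=\log(\zi/z(a))$. Theorem~\ref{th:current} and \eqref{eq:CS} give
\begin{equation}\label{eq:second}
\liminf\int_0^aI\,ds\ge
j_\infty\log\frac{\zi}{z(a)}+\int_0^aw^2(\bar\rho-n_\infty)\,ds .
\end{equation}
If $\zo$ is fixed, take $a=1$. By \eqref{eq:steady}, the last integral is at most
$0$. If $\zo\to0$, then by \eqref{eq:local} it is at most
$j_\infty\log(z(a)/p(a))$, which tends to $0$ as $a\uparrow1$ because $P(z)/z\to1$.
In both cases $n_\infty=\bar\rho$.

The limit in \eqref{eq:limphi} is now at most $C(b-a)$, so \eqref{eq:prop} gives
\[
\limsup V_L\le C\lambda^{-2}\big(R^{d-1}(b-a)+R^{-1}\big).
\]
Cut $[\gamma,1-\gamma]$ into intervals of length $h$, and apply this to each of them.
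The sum $\sum_x\phi(x/L)$ differs by $o(L^d)$ from the integral over $q$ of
$\phi(q/L)|\eta\cap(q+B_R)|/|B_R|$. The two end slabs contribute $O(\gamma L^d)$.
The theorem follows on letting $L\to\infty$, $h\to0$, $R\to\infty$ and
$\gamma\to0$, in this order.
\end{proof}

We turn to the proposition. We work near a point $q$ as above, which we take as the
origin, and at the end we average over $q$. Let $r$ be an integer with
$20d\le r\le R$. Call an event \emph{$r$-exterior} if it is determined by the spheres
outside $B_r$ and the number of spheres inside. Put
\begin{align*}
N&=|\eta\cap B_1|/v,\\
M&=\#\{x\in\eta\cap B_1:\ |x-y|\le3\text{ for some other }y\in\eta\},\\
\Gamma(A)&=\frac1{2|B_{10}|}\int_{x\in B_{10}}
(x^1-y^1)^2\,(\one_Af)(\zeta+x+y)\,d\kappa,\\
\cE&=\int\sum_{x\in\eta\cap B_{100R}}|\nabla_xf(\eta)|\,d\eta .
\end{align*}
Thus $\Gamma(A)$ is the collisional stress near the origin that comes from the event
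$A$. By Lemma~\ref{lem:mom} and the Cauchy--Schwarz inequality,
$\langle\cE\rangle=o(1)$.

The first lemma says that a sphere with a close neighbor produces stress along the
flow, however it is caged. This is not obvious, since all its contacts might be
nearly perpendicular to the flow. The curvature of the spheres compensates for that.

\begin{lemma}\label{lem:cage}
There is $C_1=C_1(d)\ge1$ such that $\E[M;A]\le C_1\Gamma(A)+C\cE$ for every
$r$-exterior event $A$.
\end{lemma}

\begin{proof}
Fix the other spheres $\eta$, and write $U=U(\eta)$ and $f(x)=f(\eta+x)$. For
$x\in U$ let $y$ be the nearest point of $\eta$, let $\omega=(x-y)/|x-y|$, and let
$u=(|x-y|^2-1)^{1/2}$. Moving $x$ within $B_{10}$ does not affect $A$. So it is enough
to prove
\begin{equation}\label{eq:cage}
\int_{U\cap B_1\cap\{|x-y|\le3\}}f
\le C\int_{\partial U\cap B_{10}}(\omega^1)^2f+C\int_{U\cap B_{10}}|\nabla f|
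\end{equation}
and then integrate over $\eta$. The open segment from $y+\omega$ to $x$ lies in $U$,
and $y$ is the nearest center along it. We call such segments rays, and we integrate
over them in polar coordinates about $y$.

Let $m=m(d)$ bound the number of centers in $B_{10}$, and let $u_0=1/(4m)$. Contracting
each ray towards $y+\omega$ by a fixed factor bounds the left side of
\eqref{eq:cage} by
\[
C\int_{U\cap B_3\cap\{u\le u_0\}}f+C\int_{U\cap B_3}|\nabla f| .
\]

On a line parallel to the first axis, consider a maximal interval $\mathcal I$ in
$U\cap\{u<2u_0\}$ which meets $B_3\cap\{u\le u_0\}$. Let $h=\sup_{\mathcal I}u$. A
shell $\{1<|x-y|^2\le1+h^2\}$ meets a line in a set of length at most $2h$. Hence
$|\mathcal I|\le2mh\le1$ and $\mathcal I\subset\bar B_4$. At each end of $\mathcal I$
the value of $u$ is $0$ or $2u_0$, so $u$ oscillates by at least $h/2$ on
$\mathcal I$. The points where $|\partial_1u|<1/(8m)$ account for at most $h/4$ of
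this. With $\chi=|\partial_1u|\,\one\{|\partial_1u|\ge1/(8m)\}$, we obtain
$\int_{\mathcal I}\chi\ge h/4\ge|\mathcal I|/(8m)$. Consequently
\[
\int_{\mathcal I}f\le8m\int_{\mathcal I}\chi f+\int_{\mathcal I}|\nabla f| .
\]
Integrating over all lines, we are left with the integral of $\chi f$ over
$U\cap B_4\cap\{u<2u_0\}$.

Along a ray, $|\partial_1u|\,d|x-y|=|\omega^1|\,du$. Moreover $\chi=0$ unless
$u\le16m|\omega^1|$. So the integral of $\chi$ along a ray is at most
$16m(\omega^1)^2$. On the ray, $f$ is at most $f(y+\omega)$ plus the integral of
$|\nabla f|$ along the ray. This proves \eqref{eq:cage}.
\end{proof}

Next we identify the balls inside which the spheres can be rearranged. A \emph{chain}
is a sequence $y_1,\dots,y_l$ of distinct points of $\eta\setminus B_r$. Its
\emph{cost} is
\[
\lfloor\dist(y_1,B_r)\rfloor+\sum_{i<l}\big\lfloor|y_{i+1}-y_i|-1\big\rfloor .
\]
We say that $B_r$ is \emph{blocked} if some chain with $30R$ points has cost less than
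$10r$. This is an $r$-exterior event. Let $\bar f$ be the average of $f$ over the
positions of the spheres in $B_r$, given their number and the spheres outside.

\begin{lemma}\label{lem:mix}
We have $\int_{\{B_r\text{ is not blocked}\}}|f-\bar f|\,d\eta\le C_R\,\cE$.
\end{lemma}

\begin{proof}
Write $\eta=\xi+\zeta$, with $\xi$ inside $B_r$ and $\zeta$ outside. For $y\in\zeta$ let
$\tau(y)$ be the positive part of $10r$ minus the least cost of a chain ending at $y$.
This is an integer, and
\[
\tau(y)\ge10r-\dist(y,B_r),\qquad |\tau(y)-\tau(y')|\le|y-y'|-1 .
\]
Since $B_r$ is not blocked, $\tau$ vanishes outside $B_{80R}$.

Move each $y\in\zeta$ to $y+t\tau(y)y/|y|$, for $0\le t\le1$. Moving two points radially
outwards by equal amounts does not decrease their distance. By the second inequality,
no overlaps occur within $\zeta$. The distances to points of $B_r$ do not decrease. By
the first inequality, the final configuration $\zeta'$ lies outside $B_{11r}$. Now
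dilate $\xi$ continuously to $3\xi$.

For fixed values of $\tau$, the maps used in these two steps are injective and do not
decrease volume. The number of possible lists of values is bounded in terms of $R$.
Integrating $\nabla f$ along the motion therefore gives
\begin{equation}\label{eq:push}
\iint_{\text{not blocked}}|f(\xi+\zeta)-f(3\xi+\zeta')|\,d\xi\,d\zeta\le C_R\,\cE .
\end{equation}

Let $k=|\xi|$, and let $\mathcal O$ be the open set of labeled $k$-tuples in $B_{10r}$
with mutual distances greater than $1$. The tuples in $\bar B_{3r}$ with mutual distances
at least $3$ form a compact subset of $\mathcal O$ which contains every $3\xi$. Any two of
them are joined by a path in $\mathcal O$. To see this, translate them by $5r$ in opposite
directions, and then move the points one at a time from the first tuple to the second.
This is possible because the complement of disjoint closed unit balls in $B_{10r}$ is
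connected when $d\ge2$.

The compact set is thus contained in a connected smooth domain
$\mathcal O'\subset\mathcal O$, depending only on $k$ and $r$. Let $c(\zeta,k)$ be the mean
of $f(\cdot+\zeta')$ over $\mathcal O'$. The $L^1$ Poincar\'e inequality on $\mathcal O'$
and \eqref{eq:push} show that the integral of $|f-c(\zeta,k)|$ over the unblocked
configurations is at most $C_R\cE$. Replacing $c(\zeta,k)$ by $\bar f$ costs at most a
factor $2$.
\end{proof}

Under $\bar f$, the $k$ spheres in $B_r$ are uniformly distributed over the hard core
configurations in a set $D$ with $B_{r-1}\subset D\subset B_r$. Let $\rho^{(k)}_m$ be
their correlation functions. Let $Z_k$ be the volume of the set of admissible labeled
$k$-tuples, and put $z_k=kZ_{k-1}/Z_k$, with $z_k=0$ for $k\le0$. Corrections of order
$1/|D|$ in this ensemble are classical \cite{LP,PT}. We derive the version we need from
the canonical Kirkwood--Salsburg equations of \cite{BPK}.

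\begin{lemma}\label{lem:can}
There is $\rho_0=\rho_0(d)>0$ such that, if $k\le\rho_0|B_r|$, then $z_k\le2\rho_0$,
$\rho^{(k)}_m\le(2\rho_0)^m$, and
\[
|\rho^{(k)}_m-\rho^{z_k}_m|\le C(r^{-d}+4^{-t})\quad\text{on }(B_{r-t})^m,
\qquad m=1,2,\quad t\ge1 .
\]
In particular, $\big|k/|B_r|-\rho(z_k)\big|\le C/r$.
\end{lemma}

\begin{proof}
The quantity $W_k=Z_{k+1}/Z_k$ is the mean volume available for one more sphere. Hence
$W_k\ge|D|-kv\ge|B_r|/2$ if $\rho_0$ is small. This gives $z_k\le2\rho_0$ and
$\rho_m^{(k)}\le z_k\cdots z_{k-m+1}\le(2\rho_0)^m$. By inclusion and exclusion, for
$x\in D$ at distance at least $1$ from a tuple $X$,
\begin{equation}\label{eq:KS}
\rho^{(k)}(x,X)=z_k\sum_{l\ge0}\frac{(-1)^l}{l!}
\int_{(x+B_1)^l}\rho^{(k-1)}(X,X')\,dX',
\end{equation}
where $\rho^{(k)}(\emptyset)=1$. The functions $\rho^z$ satisfy the same equation on
$\mathbb R^d$, with $z$ in place of $z_k$. In the norm
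$\|\varphi\|=\sup_mv^m\sup|\varphi_m|$, the sum in \eqref{eq:KS} defines an operator of
norm at most $ev$. We take $2\rho_0ev\le1/4$, so that $\|\rho^{(k)}\|\le1$.

Let $\Delta_k=\|\rho^{(k)}-\rho^{(k-1)}\|$. By \eqref{eq:KS},
$\Delta_k\le ev|z_k-z_{k-1}|+\Delta_{k-1}/4$. Inclusion and exclusion also gives
$|W_k-W_{k-1}|\le e|B_r|\Delta_k$. Since $z_k=k/W_{k-1}$,
\[
|z_{k+1}-z_k|\le2/|B_r|+4e\rho_0\Delta_k .
\]
For small $\rho_0$ we get $\Delta_{k+1}\le Cr^{-d}+\Delta_k/2$. Thus
$\Delta_k\le Cr^{-d}$ and $|z_{k+1}-z_k|\le Cr^{-d}$ throughout the range of $k$
considered.

Let $\epsilon_i$ be the norm of $\rho^{(k-i)}-\rho^{z_k}$ restricted to $B_{r-t+i}$. Then
$\epsilon_i\le2$. While $i\le t-1$, subtracting the two equations gives
$\epsilon_i\le Cir^{-d}+\epsilon_{i+1}/4$. So $\epsilon_0\le C(r^{-d}+4^{-t})$. The last
assertion follows from $k=\int_D\rho^{(k)}_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
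We decrease $\rho_0$ so that $\Pi''\ge v/2$ on $[0,2\rho_0]$, and once more in Step~2.
We require $r_0\ge20d$, $\rho_0|B_{r_0}|\ge1$ and $\rho_*\le\rho_0$. The constants $c$
and $C$ below do not depend on $r_0$ or $\rho_*$, which will be chosen last.

Put $\alpha=\Pi'(\lambda)-1$ and $\beta=\lambda\Pi'(\lambda)-\Pi(\lambda)$. Then
$0\le\alpha\le C\lambda$ and $\beta\ge c\lambda^2$. For an event $A$ let
\[
\Phi(A)=\Gamma(A)-\alpha\E[N;A]+\beta\Pb(A).
\]
A touching pair contributes $L^{-d}(x^1-y^1)^2$ to $\int(S-n)\,ds$, and $S$ is bounded.
It follows that $\Phi_L\ge\langle\Phi(\Omega)\rangle-o(1)$.

Let $r$ range over $r_0,2r_0,\dots,R$. Let $A_r$ be the event that $B_r$ is the largest
unblocked ball in this list, and let $A_*$ be the event that all of them are blocked. The
event $A_r$ is $r$-exterior, and $A_*$ is $r_0$-exterior. Split $A_r$ into the dilute part
$A_r^-$, where $k=|\eta\cap B_r|\le\rho_0|B_r|$, and the dense part $A_r^+$. From here on,
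every inequality between probabilities, expectations and values of $\Gamma$ or $\Phi$ is
understood after averaging over $q$, and up to $o(1)$.

\smallskip
\emph{Step 1: a blocked ball has many seeds nearby.} Call $y_0\in\eta$ a \emph{seed} if
there are distinct $y_0,y_1,\dots,y_R\in\eta$ such that
\[
|y_1-y_0|+\dots+|y_l-y_{l-1}|\le3l\qquad\text{for all }l\le R .
\]
Let $\Theta$ be the number of seeds in $B_1$, and $\theta=\langle\E\Theta\rangle$. Note that
$\Theta\le M$.

Take a chain that blocks $B_r$, and let $c_i$ be the cost of its $i$-th step. That step has
length at most $c_i+2$, and $\sum c_i<10r$. Call $i\le20r$ bad if
$c_i+\dots+c_{i+l-1}>l$ for some $l\le R$. As in the rising sun lemma, we can cover the bad
indices from left to right by disjoint blocks of this kind. So fewer than $10r$ indices are
bad. The remaining ones give at least $10r$ seeds in $B_{52r}$. Averaging over $q$, we get
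\begin{equation}\label{eq:block}
\Pb(B_r\text{ is blocked})\le Cr^{d-1}\theta .
\end{equation}
In particular $\Pb(A_*)\le Cr_0^{d-1}\theta$, and $\Pb(A_r)\le Cr^{d-1}\theta$ for $r<R$.

\smallskip
\emph{Step 2: dilute balls.} On $A_r^-$, Lemma~\ref{lem:mix} lets us replace $f$ by $\bar f$
in expectations of bounded functions. We may also do so in a lower bound for $\Gamma$.
Indeed, fix $0<\gamma<1$ and keep only those contacts for which no third center is within
$1+\gamma$ of $x$. Then $x$ can be moved radially away from $y$ by any $t\le\gamma$. At such
a contact,
\[
|f-\bar f|\le\gamma^{-1}\int_0^\gamma|f-\bar f|\,dt+\int_0^\gamma|\nabla_xf|\,dt ,
\]
and the integral of this over the contacts is at most $C_{R,\gamma}\cE$. The contacts we
dropped have weight at most $C\gamma$ under $\bar f$, since $\rho^{(k)}_3\le C$. Let
$L\to\infty$ and then $\gamma\to0$.

By Lemma~\ref{lem:can} and \eqref{eq:vir2}, the conditional value of $\Phi$ under $\bar f$ is
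\[
\Pi(\rho(z_k))-\Pi(\lambda)-\Pi'(\lambda)(\rho(z_k)-\lambda)+O(r^{-d}).
\]
The first $l=\lfloor r/4\rfloor$ steps from a seed in $B_1$ stay in $B_r$. The set of $l$
steps with total length at most $3l$ has volume at most
$e^{3l}(\int e^{-|w|}dw)^l=C^l$. So the conditional mean of $\Theta$ under $\bar f$ is at most
$v(2\rho_0)^{l+1}C^l$. This is at most $Cr^{-d}$ if $\rho_0$ is small enough in terms of $d$.
With $c_1=1/(2C_1)$, we conclude that
\begin{equation}\label{eq:dilute}
\Phi(A_r^-)\ge c_1\E[\Theta;A_r^-]+\tfrac v4\E[(\rho(z_k)-\lambda)^2;A_r^-]
-Cr^{-d}\Pb(A_r^-).
\end{equation}

\smallskip
\emph{Step 3: dense balls.} On $A_r^+$ we have $k-1\ge\rho_0|B_r|/2$. Consider a center
$x\in B_1$ with no other center within distance $3$. Any of the other $k-1$ spheres in $B_r$
can be moved into the shell $\{1<|y-x|<2\}$, and different choices give different labeled
configurations. So under $\bar f$ the odds that a given center in $B_1$ has a neighbor within
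distance $3$ are at least $(k-1)v/|B_r|\ge c$. By Lemma~\ref{lem:mix},
$\E[N;A_r^+]\le C\,\E[M;A_r^+]$. If $\rho_*$ is small, Lemma~\ref{lem:cage} now gives
\begin{equation}\label{eq:dense}
\Phi(A_r^+)\ge(2c_1-C\lambda)\E[M;A_r^+]+\beta\Pb(A_r^+)
\ge c_1\E[\Theta;A_r^+]+\beta\Pb(A_r^+).
\end{equation}

\smallskip
\emph{Step 4: summation.} On $A_*$ we use only Lemma~\ref{lem:cage} and $N\le C$:
\[
\Phi(A_*)\ge c_1\E[\Theta;A_*]-C\lambda\Pb(A_*).
\]
Add this to \eqref{eq:dilute} and \eqref{eq:dense}, summed over $r$. The terms containing
$\Theta$ add up to $c_1\theta$. By Step~1, the negative terms add up to at most
\[
CR^{-d}+C\sum_{r_0\le r<R}r^{-d}r^{d-1}\theta+C\lambda r_0^{d-1}\theta
\le CR^{-d}+C\big(r_0^{-1}+\lambda r_0^{d-1}\big)\theta .
\]
Choose $r_0$ large and then $\rho_*$ small, so that the last coefficient of $\theta$ is at most
$c_1/2$. Then
\begin{equation}\label{eq:final}
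\Phi_L+CR^{-d}\ge\tfrac{c_1}2\theta+\tfrac v4\E[(\rho(z_k)-\lambda)^2;A_R^-]
+c\lambda^2\Pb(A_R^+).
\end{equation}
On the other hand, the last assertion of Lemma~\ref{lem:can} and \eqref{eq:block} give
\[
V_L\le2\E[(\rho(z_k)-\lambda)^2;A_R^-]+CR^{-2}+C\,\Pb(A_R^+)+CR^{d-1}\theta .
\]
Together with \eqref{eq:final}, this proves \eqref{eq:prop}. Since $V_L\ge0$ and $R$ is
arbitrary, $\liminf\Phi_L\ge0$.
\end{proof}

\section{Discussion}\label{sec:disc}

\begin{remark}
To compare with \cite{BPS}, rescale to spheres of diameter $\varepsilon=1/L$ in the unit cube,
with generator $(\sigma^2/2)\Delta$. The flux is then $(\sigma^2/2)j\varepsilon^{-d}$ spheres
per unit time. In \cite[Remark 4.5]{BPS} it is $a\varepsilon^{-d}$, where $a$ now denotes the
injection speed, and the outlet is absorbing. By Theorem~\ref{th:current}, this flux is
produced by the reservoir with $P(\zi)=2a/\sigma^2$. Theorem~\ref{th:profile} then reads
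\[
\Pi(\bar\rho(x))=\frac{2a}{\sigma^2}\,(1-x),
\]
and the local volume fraction is $2^{-d}v\bar\rho(x)$. For rods $\Pi(\rho)=\rho/(1-\rho)$, and
this relation is the formula $(1-x)/(1-x+\sigma^2/(2a))$ of \cite[Theorem 3.1]{BPS}.
\end{remark}

\begin{remark}
The authors of \cite{BPS} doubted that their formula would persist in higher dimensions, and
for $d=2,3$ it does not, even with other constants. A profile $c(1-x)/(1-x+c')$ would force
$b_3=b_2^2$ in the expansion $\Pi(\rho)=\rho+b_2\rho^2+b_3\rho^3+\cdots$. The ratio $b_3/b_2^2$
is $4/3-\sqrt3/\pi$ for disks and $5/8$ for three-dimensional spheres \cite{HM}. In every
dimension the profile is strictly concave, because $\Pi''>0$. It is therefore not harmonic.
\end{remark}

\begin{remark}
We have not proved everything conjectured in \cite[Remark 4.5]{BPS}. Spheres enter our cube
from a reservoir, and are not pushed in mechanically. The outlet admits a backflow, although
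this may vanish arbitrarily fast as $L\to\infty$. The steady state is described through long
time averages. The profile, unlike the current, is identified only for $\zi\le z_*$. The
conjecture that a tagged sphere diffuses with a coefficient depending on its position is not
addressed here.
\end{remark}

\begin{remark}
Part of the argument for the profile holds at all densities. For fixed $\zo$, let
$\bar\rho(s)=z(s)P'(z(s))$, which is defined for all but countably many $s$. Then
\eqref{eq:second} and \eqref{eq:steady} give $\int_0^1(n_\infty-\bar\rho)\bar\rho^{-2}ds\ge0$.
In this averaged sense the cube is always at least as crowded as predicted. The converse bound
rests on the convexity of $\Pi$, which is expected to fail at the freezing transition. A proof
for dense reservoirs will presumably have to exclude jammed structures, where we only needed
the sign of their effect.
\end{remark}

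\end{document}
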